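\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=32mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\less}{\lessapprox}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\dn}[2]{\langle #1\rangle_{#2}}

\begin{document}
\title[Fourier decay on negatively curved surfaces]{Fourier decay of fractal measures on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

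\begin{abstract}
We determine the optimal decay rate for $L^2$ averages of Fourier transforms of $\alpha$-dimensional measures, $\alpha\ge2$, over every smooth surface of negative Gaussian curvature in $\R^3$. The rate is $\alpha-1+(3-\alpha)/k$, where $k$ is the largest order of contact between the surface and a line. When $k\ge4$, we also find the optimal rate for a range of $\alpha<2$. As an application, we obtain maximal estimates, sharp up to the endpoint, for planar dispersive equations whose symbol is homogeneous and has indefinite Hessian.
\end{abstract}
\maketitle

\section{Introduction}
Let $S\subset\R^3$ be a smooth surface without boundary and with negative Gaussian curvature. We prove weighted $L^2$ estimates for functions with Fourier support near $S$, and use them to find the rate at which the Fourier transform of a fractal measure decays on average over $S$. Mattila \cite{Mat} posed this decay problem for the sphere. Barron, Erdo\u{g}an and Harris \cite{BEH} state it for general submanifolds and solve it for the hyperbolic paraboloid in $\R^3$. We show that for a general $S$ the answer depends on how closely $S$ can be followed by a line.

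Write $S$ locally as the graph of a function $\phi$. The tangent line at $(\xi,\phi(\xi))$ with direction $(v,\pa_v\phi(\xi))$ has \emph{order of contact}
\[ \inf\{j\ge2:\ \pa_v^j\phi(\xi)\ne0\}. \]
This number does not depend on the coordinates. Let $k(S)$ be its supremum over all tangent lines. Since $S$ has asymptotic directions, $3\le k(S)\le\infty$. For example, a small piece of the graph of $\xi_1\xi_2+\xi_1^k+\xi_2^k$ around the origin has $k(S)=k$.

For a positive Borel measure $\mu$ on $\R^3$, let $\|\mu\|$ be its total mass and set
\[ c_\alpha(\mu)=\sup_{x\in\R^3,\ r>0}r^{-\alpha}\mu(B(x,r)). \]
With the convention $1/\infty=0$, we also set
\[
\beta_k(\alpha)=\begin{cases}1+\dfrac{\alpha-1}{k},&1\le\alpha\le2,\\[2mm] \alpha-1+\dfrac{3-\alpha}{k},&2\le\alpha\le3,\end{cases}
\qquad \alpha_k=\frac{3(1-1/k)}{2-3/k}.
\]
Thus $\alpha_3=2$, $\alpha_4=9/5$, $\alpha_5=12/7$, and $\beta_k(\alpha)\le2\alpha/3$ exactly when $\alpha\ge\alpha_k$. The notation $X\less Y$ means that $X\le C_\eps R^\eps Y$ for all $\eps>0$. Our main estimate is the following.

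\begin{theorem}\label{thm:main}
Let $k=k(S)$, let $S_0\subset S$ be compact, and let $1\le\alpha\le3$. If $\widehat f$ is supported in the $R^{-1}$-neighborhood of $S_0$, then for every $\mu$,
\[ \int|f|^2\,d\mu\less c_\alpha(\mu)\,R^{\alpha-1-\min\{\beta_k(\alpha),\,2\alpha/3\}}\|f\|_{L^2}^2 . \]
\end{theorem}

Let $\beta(\alpha,S)$ be the supremum of the numbers $\beta$ such that, for each compact $S_0\subset S$,
\begin{equation}\label{eq:decay}
\int_{S_0}|\widehat\mu(R\omega)|^2\,dS(\omega)\le C R^{-\beta}c_\alpha(\mu)\|\mu\|
\end{equation}
holds for all $R\ge1$ and all $\mu$ supported in the unit ball.

\begin{theorem}\label{thm:decay}
Let $k=k(S)$. Then
\[ \beta(\alpha,S)=\beta_k(\alpha)\qquad\text{for } \alpha_k\le\alpha\le3 . \]
In particular, this holds for every $S$ when $2\le\alpha\le3$.
\end{theorem}

One inequality comes from Theorem \ref{thm:main}, and the other from a Knapp example.

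\begin{prop}\label{prop:sharp}
Let $3\le k<\infty$. If some line has order of contact at least $k$ with $S$, then $\beta(\alpha,S)\le\beta_k(\alpha)$ for $1\le\alpha\le3$.
\end{prop}

We compare these statements with what was known. For surfaces with nonvanishing curvature one has the classical bound
\begin{equation}\label{eq:classical}
\beta(\alpha,S)\ge\max\{\min(\alpha,1),\ \alpha-1\};
\end{equation}
see \cite{Mat,Sj,Erd}. It is optimal for $\alpha\le1$, and for the hyperbolic paraboloid it is optimal for all $\alpha$ \cite{BEH}. We are not aware of an earlier improvement of \eqref{eq:classical} for general negatively curved surfaces. For positive curvature, Du and Zhang \cite{DZ} obtained the exponent $2\alpha/3$, which is sharp for the paraboloid when $\alpha\ge2$ \cite{Du}; see \cite{Zhao} for recent sharp results on the paraboloid. Theorem \ref{thm:decay} shows that, for $2\le\alpha<3$, the Du--Zhang exponent is valid for a negatively curved surface if and only if $k(S)=3$. It also shows that \eqref{eq:classical} can be improved in that range if and only if $k(S)<\infty$.

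\begin{remark}
If $k(S)=\infty$, then Proposition \ref{prop:sharp} and \eqref{eq:classical} determine $\beta(\alpha,S)$ for all $\alpha$. If $k=k(S)$ is finite, we do not settle the range $1<\alpha<\alpha_k$. There our results and \eqref{eq:classical} give
$\max\{1,2\alpha/3\}\le\beta(\alpha,S)\le\beta_k(\alpha)$.
\end{remark}

\subsection*{Carleson's problem}
Let $P\in C^\infty(\R^2\setminus\{0\})$ be real and homogeneous of degree $a>0$, and define $U_t$ by $\widehat{U_tg}=e^{itP}\widehat g$. Carleson's problem asks for which $s$ one has $U_tg\to g$ almost everywhere as $t\to0$, for all $g\in H^s(\R^2)$. It is studied through the estimate
\begin{equation}\label{eq:max}
\Big\|\sup_{0<t<1}|U_tg|\Big\|_{L^2(B(0,1))}\le C\|g\|_{H^s}.
\end{equation}
The critical exponent is $1/3$ for $P=|\xi|^2$ \cite{Bou,DGL} and $1/2$ for $P=\xi_1\xi_2$ \cite{RVV}. For $P=|\xi|^a$ with $0<a<1$, whose Hessian is indefinite, Chen, Fan, Liu and Zheng \cite{CFLZ} recently proved convergence in $H^{a/3}$ by means of an $L^2$ maximal estimate. This is the earlier result closest to ours.

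Let $k(P)$ be the supremum of the orders of contact of the graph of $P$, over $\R^2\setminus\{0\}$, with its \emph{non-horizontal} tangent lines, that is, those with $\pa_vP(\xi)\neq0$.

\begin{theorem}\label{thm:carleson}
Suppose that $a\ne2$ and that $\det\nabla^2P<0$ on $\R^2\setminus\{0\}$. Let
\[ s(P)=\frac{\min(a,1)}{2}\Big(1-\frac1{k(P)}\Big). \]
Then \eqref{eq:max} holds for $s>s(P)$ and fails for $s<s(P)$. In particular, $U_tg\to g$ almost everywhere for $g\in H^s$, $s>s(P)$.
\end{theorem}

For $P=|\xi|^a$, $0<a<1$, the positive part is contained in \cite{CFLZ}. The exponent $a/3$ is not universal, however. The theorem applies to $P=\|\xi\|^a$ for any smooth norm whose unit circle has positive curvature. One may choose the norm so that $\|(1,t)\|=(1+t)^{1/a}$ for small $|t|$, and then $s(P)=a/2$.

\medskip
Let us describe the proof of Theorem \ref{thm:main}. It rests on an idea from Kim's refinement \cite{Kim} of the Du--Zhang estimate. In a broad--narrow induction \cite{BG,DZ}, one can treat the narrow case by a weighted $L^2$ form of refined decoupling, and keep the small-scale and large-scale densities of the weight as separate factors. We carry this out for negative curvature in Theorem \ref{thm:twoscale}, where both densities are measured on planks. The planks arise because part of the narrow contribution lies along asymptotic directions and has to be rescaled anisotropically. This phenomenon, and the reduction to polynomial phases, are familiar from restriction and decoupling theory for hyperbolic surfaces \cite{Lee,Var,BMV,GO,GMO}.

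Applied directly to a measure of dimension $\alpha\ge2$, the two-scale estimate yields only two thirds of the desired gain over \eqref{eq:classical}. The loss comes from slabs that carry too much mass. We show that each point can be assigned a bounded number of directions so that, for all other normal directions, slabs behave as well as cubes of intermediate size. The exceptional directions interact with only boundedly many thin rectangles in frequency space. These are removed by the triangle inequality, at no cost, in a second induction. This step is in the spirit of the good--bad decompositions in \cite{GIOW,DORZ}.

Section \ref{sec:sharp} contains the examples. In Section \ref{sec:weighted} we state an estimate for arbitrary weights, Theorem \ref{thm:general}, and deduce Theorems \ref{thm:main} and \ref{thm:decay} from it. Section \ref{sec:carleson} treats the maximal function. The two-scale estimate is proved in Section \ref{sec:twoscale}, and Theorem \ref{thm:general} in Section \ref{sec:proof}.

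We write $x=(x',x_3)\in\R^2\times\R$ and $Q=[-1,1]^3$. For a parallelepiped $T$ centered at the origin, $\|\cdot\|_T$ is the norm with unit ball $T$, and
\[ \dn{\mu}{T}=\sup_x\frac{\mu(x+T)}{|T|},\qquad \Phi_T=|T|^{-1}(1+\|\cdot\|_T)^{-10}. \]
Nonnegative functions are identified with measures. We use three standard facts. First, $\dn{\mu}{T'}\les\dn{\mu}{T}$ if $T\subset CT'$. Second, $\dn{\mu*\Phi_T}{T'}\les\dn{\mu}{T'}$ for all $T,T'$. Third, $|g|^p\les|g|^p*\Phi_T$ for $p=1,2$ if $\widehat g$ is supported in a translate of a bounded dilate of the dual of $T$. For a cube $q$ of side $r$, $\chi_q$ denotes a Schwartz function adapted to $q$, with $|\chi_q|\ge1$ on $2q$ and Fourier support in $B(0,r^{-1})$.

\section{Sharp examples}\label{sec:sharp}
Both examples are built from a flat plate around a line of high contact. For quadrics such examples appear in \cite{RVV,BEH}.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
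Let $p\in S$ be the point of contact. Rotate so that the line is parallel to $e_1$ and $e_3$ is normal to $S$ at $p$. Nearby points of $S$ have the form
\[ \omega=p+\big(y_1,\,y_2,\,O(|y_1|^k+|y_1y_2|+y_2^2)\big). \]
Let $S_R$ be the part with $|y_1|\le cR^{-1/k}$ and $|y_2|\le cR^{-1+1/k}$, where $c$ is small. It has area $\sim R^{-1}$, and $|\omega_3-p_3|\les cR^{-1}$ on it.

Take $\chi_0\in C_c^\infty(B(0,1))$ with $\chi_0\ge0$, $\widehat{\chi_0}\ge0$ and $\widehat{\chi_0}(0)>0$, and set
\[ d\mu=(1+\cos(Rp\cdot x))\,\chi_0(R^{1-1/k}x_1,R^{1/k}x_2,x_3)\,dx . \]
Then $\|\mu\|\les R^{-1}$. Also $\widehat\mu$ is a sum of three nonnegative terms, so $\widehat\mu(R\omega)\ges R^{-1}$ on $S_R$. Hence the left side of \eqref{eq:decay} is $\ges R^{-3}$. With $r_1=R^{-1+1/k}\le r_2=R^{-1/k}$, we have
\[ c_\alpha(\mu)\les\sup_{r>0}r^{-\alpha}\min(r,r_1)\min(r,r_2)\min(r,1)=
\begin{cases}r_1r_2^{2-\alpha},&1\le\alpha\le2,\\ r_1^{3-\alpha},&2\le\alpha\le3.\end{cases} \]
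In both cases the right side equals $R^{\beta_k(\alpha)-2}$. So \eqref{eq:decay} forces $\beta\le\beta_k(\alpha)$.
\end{proof}

\begin{prop}\label{prop:sharpmax}
Suppose that $\pa_vP(\xi_0)\ne0$ and $\pa_v^jP(\xi_0)=0$ for $2\le j<k$, where $k\ge3$ is finite. Then \eqref{eq:max} requires $s\ge\frac12\min(a,1)(1-\frac1k)$.
\end{prop}
\begin{proof}
Let $\lambda$ be large and $R=\lambda^{\min(a,1)}$. Let $\widehat g$ be the indicator of the rectangle centered at $\xi_0$ with sides $cR^{-1/k}$ along $v$ and $cR^{-1+1/k}$ along $v^\perp$. On this rectangle $P$ is within $O(cR^{-1})$ of its linearization. Therefore $|U_tg(x)|\ges R^{-1}$ when $0<t<cR$ and $x+t\nabla P(\xi_0)=yv^\perp$ with $|y|\le R^{1-1/k}$. Since $\pa_vP(\xi_0)\neq0$, these points $x$ fill a parallelogram in $B(0,\lambda)$ of area $\sim R^{2-1/k}$. As $\|g\|_2^2\sim R^{-1}$, applying \eqref{eq:max} to $g(\lambda\,\cdot)$ gives $R^{1-1/k}\les\lambda^{2s}$.
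\end{proof}

\section{Weighted estimates adapted to caps}\label{sec:weighted}
Fix an integer $N\ge3$, on which implicit constants may depend. Let $\cP$ be the class of real polynomials
\[ \phi(\xi)=\xi_1\xi_2+\sum_{3\le|j|\le N}c_j\xi^j,\qquad\sum_j100^{|j|}|c_j|\le10^{-3}. \]
On $[-10,10]^2$, the derivatives of $\phi-\xi_1\xi_2$ up to order four are at most $10^{-3}$. For $R\ge1$, let $\cF(\phi,R)$ consist of the $f\in L^2(\R^3)$ with Fourier support in
\[ \{(\xi,\xi_3):\ \xi\in[-1,1]^2,\ |\xi_3-\phi(\xi)|\le R^{-1}\}. \]
For $E\subset\R^2$, we define $f_E$ by $\widehat{f_E}=1_{E\times\R}\widehat f$.

A \emph{cap} of $\phi$ is a parallelogram $\tau=\xi_\tau+L_\tau[-1,1]^2$, together with a number $D_\tau>0$, such that $2\tau\subset[-2,2]^2$ and
\[ \phi_\tau(u):=D_\tau\big[\phi(\xi_\tau+L_\tau u)-\phi(\xi_\tau)-\nabla\phi(\xi_\tau)\cdot L_\tau u\big]\in\cP . \]
The affine map
\[ \Lambda_\tau(u,u_3)=\big(\xi_\tau+L_\tau u,\ \phi(\xi_\tau)+\nabla\phi(\xi_\tau)\cdot L_\tau u+u_3/D_\tau\big) \]
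carries the graph of $\phi_\tau$ to that of $\phi$. Let $M_\tau$ be its linear part, and let $T_\tau=(M_\tau^{t})^{-1}Q$ be the dual plank. The square $[-1,1]^2$ is a cap, with $D_\tau=1$ and $T_\tau=Q$.

To describe $T_\tau$, let $A^{-1}\ge B^{-1}$ be the singular values of $L_\tau$. Let $v$ be a unit vector along the major axis of the ellipse $L_\tau B(0,1)$. Comparing Hessian determinants and Taylor coefficients of $\phi$ and $\phi_\tau$, we get
\begin{equation}\label{eq:cap}
1\les A\le B,\qquad AB\sim D_\tau,\qquad|\pa_v^j\phi(\xi_\tau)|\les A^j/D_\tau\quad(j\ge2).
\end{equation}
Up to a bounded dilation, $T_\tau$ is the plank $T(\xi_\tau,v,A,B)$, where $T(\xi,v,A,B)$ is defined by
\begin{equation}\label{eq:plank}
|v\cdot x'+x_3\pa_v\phi(\xi)|\le A,\qquad|v^\perp\cdot x'+x_3\pa_{v^\perp}\phi(\xi)|\le B,\qquad|x_3|\le AB .
\end{equation}
Its thin direction is normal to the plane $x\cdot(v,\pa_v\phi(\xi))=0$.

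For $0\le\sigma\le2$ and a function $W\ge0$, we define
\begin{align*}
\cA(W,\phi,R)&=\sup_{\tau:\,D_\tau\le R}\dn{W}{T_\tau}\,\dn{W}{(R/D_\tau)T_\tau},\\
\cB_\sigma(\mu,\phi,R)&=\sup_{\tau:\,D_\tau\le R}(R/D_\tau)^{-\sigma/3}\,\sup_{\rho\ge1}\rho^\sigma\dn{\mu}{\rho T_\tau}.
\end{align*}

\begin{theorem}\label{thm:general}
Let $\phi\in\cP$, $0\le\sigma\le2$ and $f\in\cF(\phi,R)$. Then, uniformly in $\phi$ and $\mu$,
\[ \int|f|^2\,d\mu\less\cB_\sigma(\mu,\phi,R)\|f\|_2^2 . \]
\end{theorem}

\begin{remark}[Rescaling]\label{rem:rescale}
Let $f\in\cF(\phi,R)$, let $\tau$ be a cap with $D_\tau\le R$, and let $E\subset\tau$. The function $\tilde f$ with Fourier transform $\widehat{f_E}\circ\Lambda_\tau$ belongs to $\cF(\phi_\tau,R/D_\tau)$, and $|f_E(x)|$ is a constant multiple of $|\tilde f(M_\tau^tx)|$. Push $\mu$ forward by $M_\tau^t$ and multiply it by $|\det M_\tau|$; for a function $W$ this is just the change of variables. This preserves the ratio $\int|f_E|^2d\mu/\|f_E\|_2^2$ and the densities of corresponding planks. A cap $\tau'$ of $\phi_\tau$ corresponds to a cap of $\phi$ that lies in $2\tau$ and has parameter $D_\tau D_{\tau'}$. Consequently, neither $\cA$ nor $\cB_\sigma$ increases when we pass from $(\phi,R)$ to $(\phi_\tau,R/D_\tau)$.
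\end{remark}

We now pass to smooth phases.

\begin{cor}\label{cor:smooth}
Let $\phi$ be smooth with $\det\nabla^2\phi<0$ near a compact set $\Omega\subset\R^2$. Let $m\ge2$, $0<\eps<1$ and $0\le\sigma\le2$. There is a constant $C$ such that, for $R\ge C$ and $\widehat f$ supported in $\{\xi\in\Omega,\ |\xi_3-\phi(\xi)|\le R^{-1}\}$,
\[ \int|f|^2d\mu\le CR^\eps\sup\Big[(R/D)^{-\sigma/3}\sup_{\rho\ge1}\rho^\sigma\dn{\mu}{\rho T(\xi,v,A,B)}\Big]\|f\|_2^2 . \]
The outer supremum runs over $\xi$ within $CR^{-\eps/4}$ of $\Omega$, unit vectors $v$, and $1\le A\le B$ such that
\begin{equation}\label{eq:admissible}
D:=AB\le CR,\qquad|\pa_v^j\phi(\xi)|\le CA^j/D\quad(2\le j\le m).
\end{equation}
\end{cor}
\begin{proof}
Let $r=R^{-\eps/4}$ and $N\ge m+4/\eps$. Cover $\Omega$ by $O(r^{-2})$ squares of side $r$. Losing a factor $O(R^{\eps/2})$, we may assume that $\widehat f$ lives over one of them. Let $\tilde\phi$ be the Taylor polynomial of degree $N$ of $\phi$ at its center. Within distance $O(r)$ of the square, the derivatives of $\phi-\tilde\phi$ up to order $m$ are $O(R^{-1})$.

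Normalizing the quadratic part of $\tilde\phi$, we find a parallelogram $\tau_0$ of diameter $O(r)$ that contains the square and satisfies $\tilde\phi_{\tau_0}=u_1u_2+O(r)$ coefficientwise, with $D_{\tau_0}\sim r^{-2}$. Thus $\tilde\phi_{\tau_0}\in\cP$ for large $R$. We rescale as in Remark \ref{rem:rescale}, apply Theorem \ref{thm:general} at a scale $\sim R/D_{\tau_0}$, and scale back. The resulting caps satisfy \eqref{eq:cap} and \eqref{eq:plank} for $\tilde\phi$. Since $D\les R$, replacing $\tilde\phi$ by $\phi$ changes only the constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a finite partition, we are in the setting of Corollary \ref{cor:smooth}. Let $\sigma=3-\alpha$ and $c_\alpha(\mu)=1$. If $k<\infty$, take $m=k$. By compactness, $\sum_{j=2}^k|\pa_v^j\phi(\xi)|\ges1$, so \eqref{eq:admissible} gives
\[ A\ges D^{1/k}. \]
This is trivially true if $k=\infty$.

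Let $T=T(\xi,v,A,B)$. Covering $\rho T$ by cubes of side $\rho A$, or by $O(A)$ cubes of side $\rho B$, we obtain
\[ \rho^\sigma\dn{\mu}{\rho T}\les\min\{A^{-\sigma},\ A^{-1}B^{1-\sigma}\}=\min\{A^{-\sigma},\ A^{\sigma-2}D^{1-\sigma}\}. \]
We use the first bound if $\sigma\le1$ and the second if $1\le\sigma\le2$. In both cases, $A\ges D^{1/k}$ yields
\[ \rho^\sigma\dn{\mu}{\rho T}\les D^{\alpha-1-\beta_k(\alpha)}. \]
Since $1\le D\les R$,
\[ (R/D)^{-\sigma/3}D^{\alpha-1-\beta_k(\alpha)}\les R^{-\sigma/3}+R^{\alpha-1-\beta_k(\alpha)} . \]
As $-\sigma/3=\alpha-1-2\alpha/3$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
By duality and Cauchy--Schwarz, the left side of \eqref{eq:decay} is at most
\[ \|\mu\|\sup_{\|g\|_{L^2(S_0)}=1}\int|\mathcal Eg(-Rx)|^2\,d\mu(x),\qquad\mathcal Eg(x)=\int_{S_0}e^{ix\cdot\omega}g\,dS . \]
The function $f=\chi_{RQ}\,\mathcal Eg$ has Fourier support within $R^{-1}$ of $S_0$, and $\|f\|_2^2\les R$ by Plancherel. The image of $\mu$ under $x\mapsto-Rx$ has Frostman constant $R^{-\alpha}c_\alpha(\mu)$. Hence Theorem \ref{thm:main} gives
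\[ \beta(\alpha,S)\ge\min\{\beta_k(\alpha),2\alpha/3\}. \]
Proposition \ref{prop:sharp} gives $\beta(\alpha,S)\le\beta_k(\alpha)$. If $k=\infty$, we apply it with arbitrarily large finite orders.
\end{proof}

\section{Applications to Carleson's problem}\label{sec:carleson}
Let $P$ be as in Theorem \ref{thm:carleson}. By Euler's identity, $\nabla^2P(\xi)\xi=(a-1)\nabla P(\xi)$. Since the Hessian is invertible, $a\ne1$ and $\nabla P$ does not vanish. We first show that horizontal lines are harmless.

\begin{lemma}\label{lem:horizontal}
We have $k:=k(P)\ge3$. If $k<\infty$, then
\[ |\pa_vP(\xi)|\les\sum_{j=2}^k|\pa_v^jP(\xi)|\qquad\text{for }|\xi|\sim1,\ |v|=1 . \]
\end{lemma}
\begin{proof}
Suppose $\pa_vP(\xi)=\pa_v^2P(\xi)=0$. Then the nonzero vector $\nabla^2P(\xi)v$ is orthogonal to both $\xi$ and $v$. Thus $v$ is parallel to $\xi$, and $P(\xi)=0$. In particular, the asymptotic lines at points where $P\ne0$ are non-horizontal, so $k\ge3$.

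By compactness, it suffices to prove the inequality near a pair $(\xi,v)$ where its right side vanishes. The corresponding line must be horizontal. After a rotation we may therefore assume that $\xi=v=(1,0)$, $P(1,0)=0$ and $\pa_2P(1,0)\ne0$. By homogeneity, we need only consider $\xi=(1,y)$ and $v=(1,z)$ with $y,z$ small. Then
\[ P(\xi+tv)=\pa_2P(1,0)\,(y+zt)(1+t)^{a-1}+O(y^2+z^2), \]
and this expansion may be differentiated in $t$. The coefficients of $t^2$ and $t^3$ in $(y+zt)(1+t)^{a-1}$ are linear forms in $(y,z)$ with determinant
\[ \binom{a-1}{2}^2-(a-1)\binom{a-1}{3}=\frac{a(a-1)^2(a-2)}{12}\ne0 . \]
Hence $|\pa_vP|\les|y|+|z|\les|\pa_v^2P|+|\pa_v^3P|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carleson}]
The negative part is Proposition \ref{prop:sharpmax}. For the positive part, we first claim that if $\widehat g$ is supported where $|\xi|\sim1$, then
\begin{equation}\label{eq:localmax}
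\Big\|\sup_{|t|\le R}|U_tg|\Big\|_{L^2(\R^2)}^2\less R^{1-1/k}\|g\|_2^2 .
\end{equation}
Linearize the supremum by a measurable function $t(x')$, and let $\mu$ be the image of Lebesgue measure under $x'\mapsto(x',t(x'))$. The $\mu$-measure of a plank is at most the area of its projection to $\R^2$. For $T=T(\xi,v,A,B)$, this area is $\les AB+D(B|\pa_vP(\xi)|+A)$, while $|T|\sim ABD$. By Lemma \ref{lem:horizontal} and \eqref{eq:admissible} with $m=k$,
\[ \rho\dn{\mu}{\rho T}\les\frac1B+\frac{|\pa_vP(\xi)|}{A}\les D^{-1/2}+\frac{\min(1,A^k/D)}{A}\les D^{-1/k}. \]
The resulting bound is trivially true if $k=\infty$. Now apply Corollary \ref{cor:smooth} with $\sigma=1$ to $f=\varphi(x_3/R)U_{x_3}g(x')$. Here $\varphi$ is a Schwartz function with $|\varphi|\ge1$ on $[-1,1]$ and Fourier support in $[-1,1]$. Since $\|f\|_2^2\sim R\|g\|_2^2$ and $(R/D)^{-1/3}D^{-1/k}\les R^{-1/k}$, we get \eqref{eq:localmax}.

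By Littlewood--Paley decomposition and scaling, it remains to prove that for such $g$ and $\lambda\ge1$,
\[ \Big\|\sup_{0<t<\lambda^a}|U_tg|\Big\|_{L^2(B(0,\lambda))}\les_\eps\lambda^{s(P)+\eps}\|g\|_2 . \]
For $a<1$, this is \eqref{eq:localmax} with $R=\lambda^a$.

For $a>1$, we use the usual localization in time (cf. \cite{CLV}). Let $\mathcal T$ be the linearized operator into $L^2(B(0,\lambda))$, including a smooth frequency cutoff. Let $\mathcal T_i$ be its restriction to the set where $i\lambda\le t(x')<(i+1)\lambda$. By \eqref{eq:localmax} and translation in time, $\|\mathcal T_i\|\les_\eps\lambda^{s(P)+\eps}$. Since $|\nabla P|\sim1$, the kernel of $\mathcal T\mathcal T^*$ is $O(\lambda^{-10})$ where $|t(x')-t(y')|\ge C\lambda$. So $\mathcal T\mathcal T^*$ differs from $\sum_{|i-i'|\le C+1}\mathcal T_i\mathcal T_{i'}^*$ by an operator of norm $O(1)$. This sum has norm $\les\max_i\|\mathcal T_i\|^2$, because the sets defining the $\mathcal T_i$ are disjoint.
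\end{proof}

\section{A two-scale weighted $L^2$ estimate}\label{sec:twoscale}
The next result is a counterpart of \cite[Theorem 1.1]{Kim} for negative curvature.

\begin{theorem}\label{thm:twoscale}
Let $\phi\in\cP$, $f\in\cF(\phi,R)$, and let $W\ge0$ be measurable. Then
\[ \int|f|^2W^{2/3}\less\cA(W,\phi,R)^{1/3}\|f\|_2^2 . \]
\end{theorem}

\subsection{Asymptotic directions}
For $\nu=(v,b)\in S^1\times\R$, let
\[ Z_\delta(\nu)=\{\xi\in[-1,1]^2:\ |\pa_v\phi(\xi)-b|\le\delta,\ |\pa_v^2\phi(\xi)|\le\delta\}. \]
This is the set where the vector $\nu\in\R^3$ is nearly an asymptotic direction of the graph. Note that $Z_\delta(-\nu)=Z_\delta(\nu)$.

\begin{lemma}\label{lem:cover}
Let $\phi\in\cP$ and let $\delta$ be sufficiently small.
\begin{enumerate}[label=(\roman*)]
\item A square of side $\delta$ in $[-1,1]^2$ is covered by $O(1)$ caps centered in it, with diameter $O(\delta)$ and $D_\tau\sim\delta^{-2}$.
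\item Each $Z_\delta(\nu)$ is covered by $O(1)$ caps with $\delta^{-1}\les D_\tau\les\delta^{-2}$.
\item As $\nu$ ranges over a $\delta$-separated set, the sets $Z_{C\delta}(\nu)$ have overlap $O_C(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider first a rectangle $\Delta\subset B(0,10)$ with a side $\sim\ell$ along $v$ and a side $\sim\delta$ along $v^\perp$, where $\delta\le\ell\les1$. Assume that $|\pa_v^2\phi|\les\delta/\ell$ on $\Delta$. Map $\Delta$ to the unit square and divide $\phi$ by $\ell\delta$. The new polynomial has bounded Hessian on the unit square, with determinant $\sim-1$. As its degree is at most $N$, all its derivatives of order at least two are $O(1)$ there.

At any point of the square, a linear map with bounded norm and bounded inverse turns the quadratic part into $u_1u_2$. A parabolic dilation by a small constant then produces an element of $\cP$. Hence $\Delta\cap[-1,1]^2$ is covered by $O(1)$ caps centered in it, with $D_\tau\sim(\ell\delta)^{-1}$. The case $\ell=\delta$ is (i).

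For (ii), assume that $Z_\delta(\nu)\neq\emptyset$. Then $v$ is close to a coordinate axis. Rotate so that $v=e_1$, and denote derivatives by subscripts. On $B(0,10)$ we have $|\phi_{12}|\ge0.9$ and $|\phi_{11}|\le0.1$. So the equation $\phi_1=b$ defines an analytic graph $\xi_2=\gamma(\xi_1)$ over $[-2,2]$, with $\gamma'=-\phi_{11}/\phi_{12}$. The set $Z_\delta(\nu)$ lies within vertical distance $O(\delta)$ of the part of this graph where $|\phi_{11}|\le C\delta$.

By B\'ezout's theorem, each of $\phi_{11}\pm C\delta$ either vanishes identically on the graph or has $O(1)$ zeros on it. So the part in question consists of $O(1)$ arcs or points. On each arc, $|\gamma'|\les\delta$. Therefore $Z_\delta(\nu)$ is covered by $O(1)$ rectangles $\Delta$ as above, on which $|\phi_{11}|\les\delta\les\delta/\ell$. This proves (ii).

For (iii), fix $\xi$. The function $v\mapsto\pa_v^2\phi(\xi)$ on $S^1$ has four zeros, which are uniformly simple. Thus $\xi\in Z_{C\delta}(\nu)$ confines $\nu$ to four balls of radius $O(C\delta)$.
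\end{proof}

From now on, $\cV$ is a maximal $\delta$-separated subset of $S^1\times\R$, and $C_1$ is a large constant depending only on $N$. Given a partition of $[-1,1]^2$ into squares $\theta$ of side at most $\delta$, we set
\begin{equation}\label{eq:E}
E(\nu)=\bigcup\{\theta:\ \theta\subset Z_{C_1\delta}(\nu)\},\qquad\nu\in\cV .
\end{equation}
By Lemma \ref{lem:cover}, these sets have overlap $O(1)$. Each is covered by $O(1)$ caps with $\delta^{-1}\les D_\tau\les\delta^{-2}$.

\subsection{Weighted decoupling along a curve}
In this subsection, $\less$ allows a factor $C_\eps K^\eps$. Let $h$ be a function on a bounded interval with $\|h\|_{C^3}\les1$ and $|h''|\ges1$. Let $\{I\}$ be boundedly overlapping intervals of length $\sim K^{-1}$, with centers $t_I$, and put
\[ T_I=\{y\in\R^2:\ |y_1+h'(t_I)y_2|\le K,\ |y_2|\le K^2\}. \]
Suppose that $\widehat{g_I}$ is supported in the $O(K^{-2})$-neighborhood of the graph of $h$ over $I$.

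Tile the plane by translates $T$ of $T_I$. Multiplying $g_I$ by a Schwartz partition of unity $\{\psi_T\}$, with $\widehat{\psi_T}$ supported in the dual of $T_I$, gives wave packets $g_T$. Let $T^*$ be the $K^{\eps_0}$-dilate of $T$, with $\eps_0$ small in terms of $\eps$. We use the planar case of \cite[Theorem 4.2]{GIOW}.

\begin{theorem}[Refined decoupling]\label{thm:refined}
Let $\W$ be a family of tubes for which the norms $\|g_T\|_6$ are comparable. Let $Y$ be a union of $K$-squares in a $K^2$-square, each meeting at most $M$ of the tubes $T^*$, $T\in\W$. Then, up to errors that decay rapidly in $K$,
\[ \Big\|\sum_{T\in\W}g_T\Big\|_{L^6(Y)}\less M^{1/3}\Big(\sum_{T\in\W}\|g_T\|_6^6\Big)^{1/6}. \]
\end{theorem}

The following consequence is a form of the weighted estimates in \cite{CIW} and \cite[Theorem 3.2]{Kim}. We recall the argument.

\begin{lemma}\label{lem:planar}
For every $W\ge0$ on $\R^2$,
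\[ \int\Big|\sum_Ig_I\Big|^2W^{2/3}\less\sum_I\int|g_I|^2(W*\Phi_{T_I})^{2/3}. \]
\end{lemma}
\begin{proof}
We estimate the integral over a $K^2$-square $q$, using the wave packets $g_T=g_I\chi_q\psi_T$, and then sum over $q$. Errors of size $K^{-100}W(q)^{2/3}\sum_I\|g_I\chi_q\|_2^2$ are acceptable, because $\chi_q$ decays rapidly and
\[ W(q)\les K^{13}\big(1+K^{-2}\operatorname{dist}(y,q)\big)^{10}\,(W*\Phi_{T_I})(y). \]
Up to such errors and powers of $\log K$, dyadic pigeonholing reduces matters to the following situation. We have a family $\W$ on which the norms $\|g_T\|_6$ are comparable and $W(CT^*)\sim\eta|T|$. We integrate over a union $Y$ of $K$-squares, each meeting $\sim M$ of the tubes $T^*$.

Counting incidences gives $MW(Y)\les\eta|T|\#\W$. By H\"older's inequality, Theorem \ref{thm:refined} and Bernstein's inequality,
\begin{align*}
\int_Y\Big|\sum_\W g_T\Big|^2W^{2/3}&\less(MW(Y))^{2/3}\Big(\sum_\W\|g_T\|_6^6\Big)^{1/3}\\
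&\les\eta^{2/3}\sum_\W|T|^{2/3}\|g_T\|_6^2\les\eta^{2/3}\sum_\W\|g_T\|_2^2 .
\end{align*}
If $y_T$ is the center of $T$, then $\eta\less(1+\|y-y_T\|_{T_I})^{10}(W*\Phi_{T_I})(y)$ for every $y$. Since $\psi_T$ decays rapidly, the last sum is
$\less\sum_I\int|g_I\chi_q|^2(W*\Phi_{T_I})^{2/3}$.
\end{proof}

For a square $\theta$ of side $K^{-1}$ with center $\xi_\theta$, let
\[ T_\theta=\{x:\ |x'+x_3\nabla\phi(\xi_\theta)|_\infty\le K,\ |x_3|\le K^2\}. \]

\begin{lemma}\label{lem:narrow}
Let $\phi\in\cP$, $(v,b)\in S^1\times\R$, and let $K$ be large in terms of $\delta$. Let $\Theta$ be a family of disjoint $K^{-1}$-squares in $[-1,1]^2$ with
\[ |\pa_v\phi(\xi_\theta)-b|\les K^{-1},\qquad|\pa_v^2\phi(\xi_\theta)|\ge\delta . \]
If $\widehat{g_\theta}$ is supported in the $O(K^{-2})$-neighborhood of the graph of $\phi$ over $\theta$, then
\[ \int\Big|\sum_{\theta\in\Theta}g_\theta\Big|^2W^{2/3}\le C_{\delta,\eps}K^\eps\sum_{\theta\in\Theta}\int|g_\theta|^2(W*\Phi_{T_\theta})^{2/3}. \]
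\end{lemma}
\begin{proof}
Constants in this proof may depend on $\delta$. By a rotation and a bounded shear, we may assume that $v=e_1$ and $b=0$. Splitting $\Theta$ into $O(1)$ families, we may assume that all its squares lie in a disc of radius $c\delta^2$. Since $|\phi_{11}|\ge\delta/2$ nearby, the equation $\phi_1=0$ defines a graph $\xi_1=\gamma(\xi_2)$ over the relevant range of $\xi_2$. Each $\theta\in\Theta$ lies within $O(K^{-1})$ of this graph.

Put $h(\xi_2)=\phi(\gamma(\xi_2),\xi_2)$. Along the graph,
\[ h'=\phi_2,\qquad h''=\frac{\det\nabla^2\phi}{\phi_{11}} . \]
Thus $|h''|\ges1$ and $\|h\|_{C^3}\les1$. Since $\phi_1$ vanishes on the graph, $\phi(\xi)=h(\xi_2)+O(K^{-2})$ on each $\theta\in\Theta$. Moreover, the projections $I_\theta$ of the squares $2\theta$ to the $\xi_2$-axis have bounded overlap.

We may therefore apply Lemma \ref{lem:planar} in $(x_2,x_3)$ for each fixed $x_1$. This gives the claim with the weight $(W*_{2,3}\Phi_{T_{I_\theta}})^{2/3}$ on the right, where subscripts indicate the variables of convolution. Next, $|g_\theta|^2\les|g_\theta|^2*_1\Phi_{[-K,K]}$. By Jensen's inequality, we may replace this weight by
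\[ \big(W*(\Phi_{[-K,K]}\otimes\Phi_{T_{I_\theta}})\big)^{2/3}. \]
Finally, $\nabla\phi(\xi_\theta)=(0,h'(t_{I_\theta}))+O(K^{-1})$. Hence $[-K,K]\times T_{I_\theta}$ is comparable to $T_\theta$, and the tensor product is $\les\Phi_{T_\theta}$.
\end{proof}

\subsection{Broad case}
We begin the proof of Theorem \ref{thm:twoscale}. Fix $\eps>0$. We will choose a small constant $\delta$ and then a large integer $K$, both independent of $R$. Write $w=W^{2/3}$ and $\cA=\cA(W,\phi,R)$, and assume that $\cA<\infty$. The cap $[-1,1]^2$ shows that $\dn{W}{Q}\dn{W}{RQ}\le\cA$. In particular,
\[ \int|f|^2w\les\dn{W}{Q}^{2/3}\|f\|_2^2\les R\,\cA^{1/3}\|f\|_2^2 . \]
So we may assume that $R$ is large in terms of $K$.

Partition $[-1,1]^2$ into squares $\theta$ of side $K^{-1}$, and $\R^3$ into cubes $q$ of side $K^2$. Call $\theta$ \emph{significant} for $q$ if
\[ \|f_\theta\|_{L^2(q,w)}\ge(8K^2)^{-1}\|f\|_{L^2(q,w)}. \]
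Call $q$ \emph{narrow} if the points $\nabla\phi(\xi_\theta)$, for significant $\theta$, lie within $100K^{-1}$ of a line. Otherwise, call $q$ \emph{broad}.

If $q$ is broad, choose two of these points at maximal distance, and a third at distance more than $100K^{-1}$ from the line through them. All heights of the resulting triangle exceed $100K^{-1}$. So any unit normals over the doubles of the three squares $\theta_1,\theta_2,\theta_3$ satisfy $|n_1\wedge n_2\wedge n_3|\ges K^{-2}$.

Under this condition, the multilinear restriction theorem \cite{BCT} states that
\begin{equation}\label{eq:BCT}
\|g_1g_2g_3\|_{L^1(2q_R)}\les_{K,\eps}R^{-3/2+\eps}\prod_{j=1}^3\|g_j\|_2
\end{equation}
for every cube $q_R$ of side $R$, provided $\widehat{g_j}$ is supported within $O(R^{-1})$ of the graph over $\theta_j$.

Fix a triple and a cube $q_R$, and let $g_j=f_{\theta_j}\chi_{q_R}$. We sum over the broad cubes $q$ that meet $q_R$ and have this triple. By significance and H\"older's inequality,
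\begin{align*}
\sum_q\int_q|f|^2w&\les_K\sum_qW(q)^{2/3}\prod_j\sup_q|g_j|^{2/3}\\
&\le\Big(\sum_qW(q)^2\Big)^{1/3}\Big(\sum_q\prod_j\sup_q|g_j|\Big)^{2/3}.
\end{align*}
The first sum is $\les_KR^3\dn{W}{Q}\dn{W}{RQ}\le R^3\cA$. For every $x\in q$,
\[ \sup_q|g_j|\les_K\int|g_j(x+y)|\Phi_Q(y)\,dy . \]
We integrate in $x$ and apply \eqref{eq:BCT} to the translates of the $g_j$. This bounds the second sum by the right side of \eqref{eq:BCT}. Summing over the triples and over a tiling by cubes $q_R$, we conclude that
\begin{equation}\label{eq:broad}
\sum_{q\text{ broad}}\int_q|f|^2w\le C_{K,\eps}R^\eps\cA^{1/3}\|f\|_2^2 .
\end{equation}

\subsection{Narrow case}
Let $q$ be narrow. There is a pair $(v,b)$ such that $|\pa_v\phi(\xi_\theta)-b|\le100K^{-1}$ for all significant $\theta$. Choose $\nu\in\cV$ within $\delta$ of $(v,b)$, and let $\Theta(q)$ be the set of significant squares not contained in $E(\nu)$. If $100K^{-1}\le\delta$ and $C_1$ is large, then \eqref{eq:E} shows that $|\pa_v^2\phi(\xi_\theta)|\ge\delta$ for $\theta\in\Theta(q)$.

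The insignificant squares outside $E(\nu)$ contribute at most half of $\|f\|_{L^2(q,w)}$. Hence
\[ \int_q|f|^2w\les\int_q|f_{E(\nu)}|^2w+\int\Big|\sum_{\theta\in\Theta(q)}f_\theta\chi_q\Big|^2w . \]
We apply Lemma \ref{lem:narrow} to the last term and sum over $q$, using $\sum_q|\chi_q|^2\les1$. This gives
\begin{equation}\label{eq:narrow}
\sum_{q\text{ narrow}}\int_q|f|^2w\le C\sum_{\nu\in\cV}\int|f_{E(\nu)}|^2W^{2/3}
+C_{\delta,\eps}K^\eps\sum_\theta\int|f_\theta|^2(W*\Phi_{T_\theta})^{2/3}.
\end{equation}

\subsection{Induction on scale}
Suppose that the theorem holds with constant $C_*(R')^\eps$ at all scales $R'\le R/2$, for all phases in $\cP$ and all weights. By Lemma \ref{lem:cover}, each $E(\nu)$ splits into $O(1)$ disjoint sets, each contained in a cap with $D_\tau\ges\delta^{-1}$. Each $\theta$ splits in the same way, with $D_\tau\sim K^2$.

We apply the hypothesis to each piece, using Remark \ref{rem:rescale} and the bound $\cA(W*\Phi_{T_\theta},\phi,R)\les\cA$. Since the sets $E(\nu)$ have bounded overlap, \eqref{eq:broad} and \eqref{eq:narrow} yield
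\[ \int|f|^2w\le\Big(C_{K,\eps}+C_*\big(C\delta^\eps+C_{\delta,\eps}K^{-\eps}\big)\Big)R^\eps\cA^{1/3}\|f\|_2^2 . \]
Choose $\delta$ so that $C\delta^\eps\le\frac14$, and then $K$ so that $C_{\delta,\eps}K^{-\eps}\le\frac14$. Finally, take $C_*\ge2C_{K,\eps}$ large enough to cover the bounded values of $R$ excluded above. This proves Theorem \ref{thm:twoscale}.\qed

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}
Write $\cB=\cB_\sigma(\mu,\phi,R)$, and assume that $0<\cB<\infty$. By homogeneity, we may normalize
\begin{equation}\label{eq:normal}
\sup_{\rho\ge1}\rho^\sigma\dn{\mu}{\rho Q}=1,\qquad\text{so that}\qquad\cB\ge R^{-\sigma/3}.
\end{equation}
Then $\int|f|^2d\mu\les\|f\|_2^2$, which proves the theorem for bounded $R$.

\subsection{Heavy slabs}
An \emph{$(A,B)$-slab with normal $n\in S^2$} is a set of the form
\[ \{x:\ |x-x_0|\le B,\ |(x-x_0)\cdot n|\le A\}. \]
By \eqref{eq:normal}, the density of $\mu$ in such a slab is $\les A^{-\sigma}$. A C\'ordoba-type count improves this to $(AB)^{-\sigma/2}$, once a single direction is excluded at each point.

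\begin{lemma}\label{lem:slab}
Assume \eqref{eq:normal}, and let $1\le A\le B$. There is a Borel map $\mathbf n:\R^3\to S^2$, with countably many values, such that for $0<\delta<1$ and every $(A,B)$-slab $\Pi$ with normal $n$,
\[ \mu\big(\{x\in\Pi:\ |\mathbf n(x)\wedge n|\ge\delta\}\big)\les\delta^{-1}(AB)^{-\sigma/2}AB^2 . \]
\end{lemma}
\begin{proof}
Let $H=(AB)^{-\sigma/2}AB^2$, so that $H^2=A^{2-\sigma}B^{4-\sigma}$. Partition $\R^3$ into cubes $q$ of side $B$. For each $q$, select $(A,B)$-slabs $\Pi_1,\Pi_2,\dots$ for as long as possible, subject to
\[ \mu\Big(q\cap\Pi_i\setminus\bigcup_{i'<i}\Pi_{i'}\Big)>H . \]
On the set in this formula, let $\mathbf n$ be the normal $n_i$ of $\Pi_i$. The selection stops after at most $\mu(q)/H\les B^{3-\sigma}/H$ steps. On the rest of $q$, let $\mathbf n$ be any constant.

A slab $\Pi$ meets $O(1)$ cubes $q$. In each of them, the part of $\Pi$ outside the selected slabs has measure at most $H$. If $|n_i\wedge n|\ge\delta$, then $\Pi\cap\Pi_i$ lies in a box of dimensions $O(A)\times O(A/\delta)\times O(B)$. Covering this box by cubes of side $A$ gives $\mu(\Pi\cap\Pi_i)\les\delta^{-1}A^{2-\sigma}B$. The sum over these $i$ is
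\[ \les\delta^{-1}A^{2-\sigma}B^{4-\sigma}/H=\delta^{-1}H.\qedhere \]
\end{proof}

Fix $0<\eps<1$ and let $\eps_1=\eps/10$. Consider the pairs $A'\le B'$ of scales of the form $R^{i\eps_1}$, where $0\le i\le\lceil1/\eps_1\rceil$. Their number $J$ depends only on $\eps$. Let $\mathbf n_1,\dots,\mathbf n_J$ be the maps given by Lemma \ref{lem:slab} for these pairs.

Let $\delta$ be the reciprocal of a large integer, to be chosen independently of $R$. We may assume that $R$ is large in terms of $\delta$. Partition $[-1,1]^2$ into squares $\theta$ of side $\delta$, and define $E(\nu)$ by \eqref{eq:E}. If $\mathbf n_j(x)$ is parallel to $(v,b)\in S^1\times\R$, choose $\nu_j(x)\in\cV$ within $\delta$ of $(v,b)$. If $\mathbf n_j(x)$ is vertical, choose $\nu_j(x)$ arbitrarily. Set
\[ E_x=\bigcup_{j=1}^JE(\nu_j(x)),\qquad G_\theta=\{x:\ \theta\not\subset E_x\},\qquad\mu_\theta=1_{G_\theta}\mu . \]
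Then $f(x)=f_{E_x}(x)+\sum_\theta1_{G_\theta}(x)f_\theta(x)$, and so
\begin{equation}\label{eq:split}
\int|f|^2d\mu\les\delta^{-2}\sum_\theta\int|f_\theta|^2d\mu_\theta+\int|f_{E_x}(x)|^2d\mu(x).
\end{equation}
We call these terms the good part and the bad part.

\subsection{Good part}
\begin{lemma}\label{lem:good}
Let $\tau$ be a cap with $D_\tau\le R$ and $\operatorname{dist}(\xi_\tau,\theta)\les\delta$. Then, for $1\le\rho\le R/D_\tau$,
\[ \dn{\mu_\theta}{\rho T_\tau}\les\delta^{-1}R^{3\eps_1}(\rho^2D_\tau)^{-\sigma/2}. \]
\end{lemma}
\begin{proof}
Let $A,B,v$ be as in \eqref{eq:cap}. If $A\ge\delta B$, then \eqref{eq:normal} already gives
\[ \dn{\mu}{\rho T_\tau}\les(\rho A)^{-\sigma}\les\delta^{-1}(\rho^2D_\tau)^{-\sigma/2}. \]

Suppose that $A<\delta B$, so that $|\pa_v^2\phi(\xi_\tau)|\les\delta$ by \eqref{eq:cap}. Let $n$ be a unit vector parallel to $(v,\pa_v\phi(\xi_\tau))$. Since $1\les\rho A\le\rho B\les R$, one of our pairs, say the $j$th, satisfies
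\[ \rho A\les A'\les R^{\eps_1}\rho A,\qquad\rho B\les B'\les R^{\eps_1}\rho B . \]

We claim that $|\mathbf n_j(x)\wedge n|\ge\delta$ for $x\in G_\theta$. Otherwise, one of $\pm\nu_j(x)$ is within $O(\delta)$ of $(v,\pa_v\phi(\xi_\tau))$. Since $|\pa_v^2\phi(\xi_\tau)|\les\delta$ and $\theta$ lies within $O(\delta)$ of $\xi_\tau$, it follows that $\theta\subset Z_{C_1\delta}(\nu_j(x))$. Here we take $C_1$ large compared with the implicit constants, which depend only on $N$. Thus $\theta\subset E_x$, which contradicts $x\in G_\theta$.

By \eqref{eq:plank}, any translate of $\rho T_\tau$ is covered by $O(A)$ many $(A',B')$-slabs with normal $n$. By the claim and Lemma \ref{lem:slab}, its $\mu_\theta$-measure is
\[ \les A\,\delta^{-1}(A'B')^{-\sigma/2}A'(B')^2\les\delta^{-1}R^{3\eps_1}(\rho^2D_\tau)^{-\sigma/2}\rho^3A^2B^2 . \]
Since $|\rho T_\tau|\sim\rho^3A^2B^2$, the lemma follows.
\end{proof}

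Let $W=\mu_\theta*\Phi_Q$. By \eqref{eq:normal}, $W\les1$, and therefore
\[ \int|f_\theta|^2d\mu_\theta\les\int|f_\theta|^2W\les\int|f_\theta|^2W^{2/3}. \]
Cover $\theta$ by $O(1)$ caps as in Lemma \ref{lem:cover}(i), rescale each of them, and apply Theorem \ref{thm:twoscale}. By Remark \ref{rem:rescale}, only caps $\tau$ with $\operatorname{dist}(\xi_\tau,\theta)\les\delta$ occur in the resulting supremum. For these, Lemma \ref{lem:good} with $\rho=1$ and $\rho=R/D_\tau$ gives
\[ \dn{W}{T_\tau}\dn{W}{(R/D_\tau)T_\tau}\les_\delta R^{6\eps_1}D_\tau^{-\sigma/2}(R^2/D_\tau)^{-\sigma/2}=R^{6\eps_1-\sigma}. \]
The shape of the cap has disappeared from the bound. Using \eqref{eq:normal} and orthogonality, we obtain
\begin{equation}\label{eq:goodpart}
\sum_\theta\int|f_\theta|^2d\mu_\theta\les_{\delta,\eps}R^{3\eps_1-\sigma/3}\|f\|_2^2\le R^\eps\cB\|f\|_2^2 .
\end{equation}

\subsection{Bad part and induction on scale}
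For a nonempty finite set $F\subset\cV$, let $E(F)=\bigcap_{\nu\in F}E(\nu)$. By inclusion--exclusion, $1_{E_x}$ is a signed sum of fewer than $2^J$ functions $1_{E(F)}$, with distinct $F$. Hence, for every $x$,
\[ |f_{E_x}(x)|^2\le2^J\sum_F|f_{E(F)}(x)|^2, \]
where the sum now runs over all $F$. A point lies in $O(1)$ of the sets $E(\nu)$, and hence in $O(1)$ of the sets $E(F)$. It follows that
\[ \sum_F\|f_{E(F)}\|_2^2\les\|f\|_2^2 . \]
Each $E(F)$ splits into $O(1)$ disjoint sets, each contained in a cap with $\delta^{-1}\les D_\tau\les\delta^{-2}$.

Suppose that Theorem \ref{thm:general} holds with constant $C_*(R')^\eps$ at all scales $R'\le R/2$, for all phases in $\cP$ and all measures. By Remark \ref{rem:rescale},
\[ \int|f_{E_x}(x)|^2d\mu(x)\le C2^JC_*(\delta R)^\eps\cB\|f\|_2^2 . \]
Together with \eqref{eq:split} and \eqref{eq:goodpart}, this gives
\[ \int|f|^2d\mu\le\big(C_{\delta,\eps}+C2^J\delta^\eps C_*\big)R^\eps\cB\|f\|_2^2 . \]
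Neither $C$ nor $J$ depends on $\delta$. We choose $\delta$ so that $C2^J\delta^\eps\le\frac12$, and then $C_*\ge2C_{\delta,\eps}$ large enough to cover bounded $R$. The estimate then holds at scale $R$ with constant $C_*R^\eps$, which completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{BEH} A. Barron, M. B. Erdo\u{g}an and T. L. J. Harris, \emph{Fourier decay of fractal measures on hyperboloids}, Trans. Amer. Math. Soc. 374 (2021).
\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
\bibitem{Bou} J. Bourgain, \emph{A note on the Schr\"odinger maximal function}, J. Anal. Math. 130 (2016).
\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{BMV} S. Buschenhenke, D. M\"uller and A. Vargas, \emph{Fourier restriction for smooth hyperbolic 2-surfaces}, Math. Ann. 387 (2023).
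\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. 40 (2024).
\bibitem{CFLZ} J. Chen, D. Fan, Z. Liu and D. Zheng, \emph{Almost everywhere convergence of fractional Schr\"odinger means in the plane}, arXiv:2612.32799.
\bibitem{CLV} C.-H. Cho, S. Lee and A. Vargas, \emph{Problems on pointwise convergence of solutions to the Schr\"odinger equation}, J. Fourier Anal. Appl. 18 (2012).
\bibitem{Du} X. Du, \emph{Upper bounds for Fourier decay rates of fractal measures}, J. Lond. Math. Soc. 102 (2020).
\bibitem{DGL} X. Du, L. Guth and X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\R^2$}, Ann. of Math. 186 (2017).
\bibitem{DORZ} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{Weighted refined decoupling estimates and application to Falconer distance set problem}, arXiv:2309.04501.
\bibitem{DZ} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. 189 (2019).
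\bibitem{Erd} M. B. Erdo\u{g}an, \emph{A note on the Fourier transform of fractal measures}, Math. Res. Lett. 11 (2004).
\bibitem{GO} S. Guo and C. Oh, \emph{A restriction estimate for surfaces with negative Gaussian curvatures}, Peking Math. J. 7 (2024).
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
\bibitem{GMO} L. Guth, D. Maldague and C. Oh, \emph{$l^2$ decoupling theorem for surfaces in $\R^3$}, preprint, 2024.
\bibitem{Kim} J. Kim, \emph{Weighted decoupling with lower-dimensional frequency localization}, arXiv:2605.02246.
\bibitem{Lee} S. Lee, \emph{Bilinear restriction estimates for surfaces with curvatures of different signs}, Trans. Amer. Math. Soc. 358 (2006).
\bibitem{Mat} P. Mattila, \emph{Spherical averages of Fourier transforms of measures with finite energy; dimension of intersections and distance sets}, Mathematika 34 (1987).
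\bibitem{RVV} K. M. Rogers, A. Vargas and L. Vega, \emph{Pointwise convergence of solutions to the nonelliptic Schr\"odinger equation}, Indiana Univ. Math. J. 55 (2006).
\bibitem{Sj} P. Sj\"olin, \emph{Estimates of spherical averages of Fourier transforms and dimensions of sets}, Mathematika 40 (1993).
\bibitem{Var} A. Vargas, \emph{Restriction theorems for a surface with negative curvature}, Math. Z. 249 (2005).
\bibitem{Zhao} Zhao, \emph{Sharp Fourier decay of fractal measures on the paraboloid in $\R^3$}, arXiv:2612.20943.
\end{thebibliography}
\end{document}
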